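\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\title{Sharp fluctuations for internal diffusion-limited aggregation\\ with uniform starting points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider internal diffusion-limited aggregation on $\Z^d$, $d\ge2$, with every particle released from a uniform site of the current aggregate. Benjamini, Duminil-Copin, Kozma and Lucas showed that the aggregate of radius $r$ is a ball up to an error $O(r^{1-c})$. We prove that the inner and outer errors have exact order $\log r$ when $d=2$ and $\sqrt{\log r}$ when $d\ge3$. We also identify the leading constants, both in probability and for the almost sure upper and lower limits.

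\medskip
Pour l'agr\'egation interne \`a points de d\'epart uniformes, nous d\'eterminons au premier ordre les \'ecarts int\'erieur et ext\'erieur \`a la boule de rayon $r$. Ils sont d'ordre $\log r$ dans le plan et $\sqrt{\log r}$ en dimension sup\'erieure.

\emph{Keywords:} growth model, IDLA, obstacle problem, log-correlated field.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

In internal diffusion-limited aggregation (IDLA), random walks leave the origin one after another, and each stops at the first vacant site it finds. Lawler, Bramson and Griffeath \cite{LBG} proved that the limit shape on $\Z^d$ is a ball. Asselah and Gaudilli\`ere \cite{AG1,AG2} and Jerison, Levine and Sheffield \cite{JLS1,JLS2} bounded the error at radius $r$ by $C\log r$ for $d=2$ and by $C\sqrt{\log r}$ for $d\ge3$. For $d\ge3$ this order is attained infinitely often \cite{AG3}. In the plane a matching lower bound is conjectured in \cite{JLS1,AG3}, in agreement with the Gaussian limit found in \cite{JLS3}.

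Benjamini, Duminil-Copin, Kozma and Lucas \cite{BDKL} introduced the variant, called uIDLA, in which each walk starts at a uniform site of the aggregate. An irregularity of the aggregate now changes the source of all later particles, and a thin tentacle can be fed from inside. They proved that the limit shape is still a ball, with an error $O(r^{1-c})$ for some unspecified $c>0$. They expected the true fluctuations to be far smaller than this, though somewhat larger than those of IDLA. The question is raised again in the survey \cite{SH}. We know of no later improvement, and of no lower bound.

This paper determines the fluctuations of uIDLA to first order in every dimension $d\ge2$.

\subsection{The model and the main theorem}

Set $A_1=\{0\}$. Given $A_1,\dots,A_s$, start a simple random walk at a uniform site of $A_s$, let $Y_s$ be the first site it visits outside $A_s$, and set $A_{s+1}=A_s\cup\{Y_s\}$. Let $\omega_d$ be the volume of the unit ball and $r_t=(t/\omega_d)^{1/d}$. The inner and outer errors, and their scale, are
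\[
\delta_t^-=r_t-\min_{x\notin A_t}|x|,\qquad \delta_t^+=\max_{x\in A_t}|x|-r_t,\qquad
L_t=\begin{cases}\log r_t,&d=2,\\ \sqrt{\log r_t},&d\ge3.\end{cases}
\]

Two lattice constants appear when $d\ge3$. The first is $g_0$, the expected number of visits of the walk to its starting point, time $0$ included. The second measures the cost of a tentacle. A \emph{link} is a triple $(S,x,y)$ with $S\subset\Z^d$ finite and connected and $x,y\in S$. Its \emph{weight} is $\gamma=-\log\PP_y(\text{the walk hits $x$ before leaving $S$})$. Define
\begin{equation}\label{eq:kappa}
\kappa_d=\inf\frac{\sum_{i\le j}\gamma_i|S_j|}{\big|\sum_j(y_j-x_j)\big|^2},
\end{equation}
where the infimum runs over finite sequences of links $(S_j,x_j,y_j)$, of weights $\gamma_j$, for which the denominator is not zero. We will see that $\kappa_d>0$.

\begin{theorem}\label{thm:main}
Put $\alpha_2^-=\alpha_2^+=1/\sqrt\pi$, and for $d\ge3$ put $\alpha_d^-=\sqrt{g_0/d}$ and $\alpha_d^+=1/\sqrt{\kappa_d}$. For every $d\ge2$ and both signs, $0<\alpha_d^\pm<\infty$ and
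\[
\frac{\delta_t^\pm}{L_t}\longrightarrow\alpha_d^\pm\sqrt{d-1}\quad\text{in probability.}
\]
Moreover, almost surely,
\[
\liminf_{t\to\infty}\frac{\delta_t^\pm}{L_t}=\alpha_d^\pm\sqrt{d-1},\qquad
\limsup_{t\to\infty}\frac{\delta_t^\pm}{L_t}=\alpha_d^\pm\sqrt d .
\]
\end{theorem}

\paragraph{Remarks}
Write $B[z,a]=\{x\in\Z^d:|x-z|\le a\}$, $B[a]=B[0,a]$ and $b_n=|B[n]|$. In the form used in \cite{BDKL}, the theorem gives, for every $\ep>0$, almost surely for large $n$,
\[
B\big[n-(\alpha_d^-\sqrt d+\ep)L_{b_n}\big]\subseteq A_{b_n}\subseteq B\big[n+(\alpha_d^+\sqrt d+\ep)L_{b_n}\big].
\]
Each inclusion fails infinitely often if $\ep<0$. In particular uIDLA obeys bounds of the same order as those known for IDLA. We do not evaluate $\kappa_d$, and we claim nothing about standard IDLA.

\subsection{Structure of the paper}

Section~\ref{sec:lemmas} writes the aggregate as the Laplacian of an averaged odometer plus a martingale noise, estimates the noise, and rules out long thin tentacles. Section~\ref{sec:stab} deduces $\delta_t^\pm=O(L_t)$ from the maximum principle. Section~\ref{sec:high} treats $d\ge3$, where the errors come from small holes and thin tentacles. Section~\ref{sec:plane} treats $d=2$, where they are the extremes of an approximately Gaussian log-correlated field.

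Several ideas are borrowed. Testing against the Green function of a ball goes back to \cite{LBG}, and the comparison function of Section~\ref{sec:stab} is that of Levine and Peres \cite{LP}. Martingales built from a Poisson kernel, and their combination with a thin tentacle estimate, are due to \cite{JLS1,JLS2}. Lemma~\ref{lem:halve} adapts \cite[Lemma A]{JLS1}, using a crossing bound of the kind found in \cite{AG2,BDKL}. Forcing holes and tentacles is the strategy of \cite{AG3}. A decomposition into a potential and a Green function martingale is also central to the recent shape theorem for centrally excited walks \cite{BNPS}. Other sources are named where they are used.

\paragraph{Further notation}
We write $r=r_t$ and $L=L_t$. \emph{Eventually} means almost surely for all large $t$. The symbols $o(\cdot)$ and $O(\cdot)$ are meant almost surely and uniformly in the other variables. Constants $c,C$ are deterministic, and may depend on $d$ and on parameters that have been fixed. The only result we take from \cite{BDKL} is its Theorem 1.1, in this form: there is $\vartheta\in(0,1)$ such that
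\begin{equation}\label{eq:apriori}
\delta_t^\pm\le r^\vartheta\quad\text{eventually.}
\end{equation}
Since $A_t$ increases,
\begin{equation}\label{eq:interp}
\delta_{t'}^-\le\delta_t^-+O(1)\quad\text{and}\quad\delta_t^+\le\delta_{t'}^++O(1)\qquad\text{if }0\le t'-t=O(r^{d-1}).
\end{equation}

Let $\partial D$ be the outer vertex boundary of $D$, and $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$. Let $G_D$ be the Green function of the walk killed on leaving $D$. A number $R$ in place of the subscript $D$ stands for $B[R]$. We use the following standard facts, for which see \cite{LL}. Let $g$ be the Green function of $\Z^d$ if $d\ge3$, and minus the potential kernel if $d=2$. Then $\Delta g=-\one_{\{0\}}$ and
\begin{equation}\label{eq:g}
g(x)=\mathsf g(|x|)+O(|x|^{-d}),\qquad\text{where }\mathsf g'(a)=-2a^{1-d}/\omega_d .
\end{equation}
The $n$-step transition probabilities are at most $Cn^{-d/2}$. The mean exit time of $B[R]$ from $x\in B[R]$ lies between $R^2-|x|^2$ and $(R+1)^2-|x|^2$. For $a\ge2$ we have $G_{B[z,2a]}(z,\cdot)\ge ca^{2-d}$ on $B[z,a]$, and $G_{B[z,a]}\le C\log a$. Finally, with maxima over $B[x,a]$,
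\begin{equation}\label{eq:grad}
|f(y)-f(x)|\le C\big(a^{-1}\max|f|+a\max|\Delta f|\big)\qquad(y\sim x).
\end{equation}

\section{Noise and tentacle lemmas}\label{sec:lemmas}

Let $\cF_s=\sigma(A_1,\dots,A_s)$ and let $\nu_s$ be the law of $Y_s$ given $\cF_s$. Let $T_s(x)$ be the mean exit time of $A_s$ for a walk started at $x$, so $T_s=0$ off $A_s$. We identify measures with their densities, write $\nu(f)=\sum_x\nu(x)f(x)$, and define the odometer and the noise by
\[
U_t=\sum_{s<t}\frac{t}{s(s+1)}T_s,\qquad \eta_t=\sum_{s<t}\frac t{s+1}\big(\one_{\{Y_s\}}-\nu_s\big).
\]
The function $U_t$ is nonnegative and vanishes off $A_t$. For finite $D$ put
\[
N_D(y)=\eta_t\big(G_D(\cdot,y)\big),\qquad V_D=U_t-N_D .
\]

\begin{lemma}\label{lem:id}
We have $\Delta T_s=s\nu_s-\one_{A_s}$ on $\Z^d$, and $\Delta V_D=\one_{A_t}-t\one_{\{0\}}$ on $D$.
\end{lemma}

\begin{proof}
On $A_s$ we have $\Delta T_s=-1$. For $y\notin A_s$, decomposing on the last step and using the symmetry of the Green function gives $s\nu_s(y)=\frac1{2d}\sum_{z\sim y}\sum_xG_{A_s}(x,z)=\Delta T_s(y)$. Hence
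\begin{equation}\label{eq:step}
\frac{\one_{A_{s+1}}}{s+1}-\frac{\one_{A_s}}s=\frac{\one_{\{Y_s\}}-\nu_s}{s+1}+\frac{\Delta T_s}{s(s+1)} .
\end{equation}
Summing gives $\one_{A_t}=t\one_{\{0\}}+\eta_t+\Delta U_t$. Finally $\Delta N_D=-\eta_t$ on $D$.
\end{proof}

The next lemma uses no geometry, only the fact that no site is added twice.

\begin{lemma}\label{lem:conc}
Let $f$ be deterministic with finite support, let $w_s\in[0,1]$ be deterministic, and put $X=\sum_{s<t}w_s(f(Y_s)-\nu_s(f))$. If $\ep\in(0,1]$ and $\lambda\in\R$ satisfy $\lambda f\ge\ep-1$, then
\begin{equation}\label{eq:laplace}
\EE e^{\lambda X}\le\exp\big(\lambda^2\|f\|_2^2/(2\ep)\big).
\end{equation}
Consequently $|X|\le C(\|f\|_2\sqrt u+\|f\|_\infty u)$ with probability at least $1-2e^{-u}$. If $f\ge0$, then $X\le\|f\|_2\sqrt{2u}$ with probability at least $1-e^{-u}$.
\end{lemma}

\begin{proof}
For $a\ge\ep-1$ we have $e^{a-a^2/(2\ep)}\le1+a$. With $a=\lambda w_sf(Y_s)$, the conditional mean of the left side is thus at most $1+\lambda w_s\nu_s(f)\le e^{\lambda w_s\nu_s(f)}$. Therefore $\EE\exp(\lambda X-\frac{\lambda^2}{2\ep}\sum_sf(Y_s)^2)\le1$. The $Y_s$ are distinct, so $\sum_sf(Y_s)^2\le\|f\|_2^2$. The tail bounds follow from Markov's inequality, with $\ep=1/2$ and $\ep=1$ respectively.
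\end{proof}

We always take $u=C\log r$ with $C$ large. By Borel--Cantelli, the bounds then hold eventually for polynomially many functions $f$ at once.

\begin{lemma}\label{lem:green}
If $0<|y|\le R$ and $k=R+1-|y|$, then $G_R(x,y)\le Ck(1+|x-y|)^{1-d}$ for all $x$.
\end{lemma}

The proof is in the appendix. Given $\ep\in(0,1/2]$, split $\eta_t=\eta_t'+\eta_t''$, where $\eta_t'$ collects the terms with $s<(1-\ep)t$. We take $\ep=1/2$ in this splitting unless stated otherwise. Lemma~\ref{lem:conc} applies to $(1-\ep)\eta''_t(f)$. The early terms carry large factors $t/(s+1)$ and need a separate argument.

\begin{lemma}\label{lem:noise}
Fix $\ep$. Eventually, for all integers $R$ and sites $y$ with $r-3r^\vartheta\le|y|\le R\le r+3r^\vartheta$, and with $k=R+1-|y|$,
\[
\big|\eta_t'(G_R(\cdot,y))\big|\le\begin{cases}CkL,&d=2,\\ CkL^{11/12},&d\ge3,\end{cases}
\qquad\text{and}\qquad |N_R(y)|\le CL(k+L).
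\]
\end{lemma}

\begin{proof}
Let $f=G_R(\cdot,y)$. On $B[(1-\frac\ep{4d})r]$ it is harmonic and at most $Ckr^{1-d}$. By \eqref{eq:grad}, $|f(x)-f(0)|\le Ck|x|/t$ on $B[(1-\frac\ep{2d})r]$. Since $\partial A_s\subseteq B[s]$, the terms of $\eta'_t(f)$ with $s\le\sqrt L$ add up to at most $Ck\sqrt L$ in absolute value.

Multiply each remaining term by the indicator of $\{\delta_s^+\le r_s^\vartheta\}\in\cF_s$. Eventually this changes nothing, by \eqref{eq:apriori}. We obtain martingale differences bounded by $Cks^{1/d-1}$. The squares of these bounds sum to at most $Ck^2\log r$ if $d=2$, and to at most $Ck^2L^{-1/6}$ if $d\ge3$. Azuma's inequality and Borel--Cantelli give the first claim.

By Lemma~\ref{lem:green}, $\|f\|_2\le Ck\sqrt{\log r}$ and $\|f\|_\infty\le Ck$ if $d=2$. If $d\ge3$, then $\|f\|_2\le Ck$ and $\|f\|_\infty\le g_0$. In both cases Lemma~\ref{lem:conc} gives $|\eta_t''(f)|\le CL(k+L)$.
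\end{proof}

\begin{lemma}\label{lem:halve}
There is $C_0$ such that eventually the following holds for all sites $z$ with $\big||z|-r\big|\le r^\vartheta$, all $a\le r^\vartheta$ and all integers $M\ge C_0\sqrt{\log r}$. If $|A_t\cap B[z,a]|\le M$, then $|A_t\cap B[z,a-h_M]|\le M/2$, where
\[
h_M=C_0\big(M^{1/d}+(\log r)^{(d-1)/d}M^{-(d-2)/d}\big).
\]
\end{lemma}

\begin{proof}
For a large constant $K$ put $k=\lceil K(1+M^{-1}\log r)\rceil$ and $w=K(M/k)^{1/d}$. If $C_0$ is large, then $w\ge K$ and $kw+1\le h_M$. It suffices to prove the implication for integers $a\ge kw$ and for $M\le2t$, with $kw$ in place of $h_M$. Let $Q=B[z,a]$. Call a particle a \emph{crosser} if it starts outside $Q$ and settles in $B[z,a-kw]$.

By \eqref{eq:apriori}, eventually no such $Q$ meets $A_{t_0}$, where $t_0=\lfloor t(1-Cr^{\vartheta-1})\rfloor$. If the implication fails, one of two events therefore occurs:
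\begin{itemize}
\item[(i)] at least $M/4$ particles start in $Q$ at steps $s\in[t_0,t)$ with $|A_s\cap Q|\le M$;
\item[(ii)] at least $M/4$ of the first $M$ particles that settle in $Q$ are crossers.
\end{itemize}
With $j=\lceil M/4\rceil$, event (i) has probability at most $\binom{t-t_0}j(M/t_0)^j\le(Cr^{\vartheta-1})^j$. This is smaller than any power of $r$.

For (ii), condition on $\cF_s$ and assume $|A_s\cap Q|\le M$. Cut $Q\setminus B[z,a-kw]$ into $k$ concentric shells of width $w$. At least $k/2$ of them are \emph{sparse}, meaning that they contain at most $2M/k=2(w/K)^d$ sites of $A_s$. Run a walk for $\lfloor w^2/40\rfloor$ steps from a site within distance $1$ of the middle sphere of a sparse shell. It moves a distance $w/3$ with probability at most $9/40$, by Doob's inequality. It ends on an occupied site of the shell with probability at most $CK^{-d}\le1/4$. So it meets a vacant site before leaving the shell with probability at least $1/2$.

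Let $p$ be the probability that the particle starts outside $Q$ and reaches the middle of the outermost sparse shell. It settles in $Q$ with probability at least $p/2$, and it is a crosser with probability at most $p2^{-k/2}$. Summing over the step at which it arrives, each of the first $M$ particles settling in $Q$ is a crosser with probability at most $2^{1-k/2}$, given the history up to the previous one. Hence (ii) has probability at most
\[
2^M2^{(1-k/2)M/4}\le2^{-(K/8)\log r}.
\]
For $K$ large, both bounds are summable over $z,a,M$ and $t$.
\end{proof}

\begin{corollary}\label{cor:dense}
There are $b,C>0$ such that, with $a_0=L^{2/3}$ if $d=2$ and $a_0=CL$ if $d\ge3$, eventually $|A_t\cap B[z,a]|\ge ba^d$ for all $z\in A_t$ with $|z|\ge r-r^\vartheta$ and all $a\in[a_0,r^\vartheta]$.
\end{corollary}

\begin{proof}
Suppose not. Let $M_0=\lceil C_0\sqrt{\log r}\rceil$ and let $J\ge0$ be minimal with $2^JM_0\ge ba^d$. Apply Lemma~\ref{lem:halve} with $M=2^JM_0,\dots,2M_0$ in turn. The widths $h_M$ add up to at most $C'(b^{1/d}a+L)$ if $d\ge3$, and to at most $C'(b^{1/2}a+\sqrt{\log r}\log a)$ if $d=2$. This is at most $a/2$ when $b$ is small and $C$ is large. So $|A_t\cap B[z,a/2]|\le M_0<a/2$. But $A_t$ contains a path from $z$ to $0$, which has at least $a/2$ sites in this ball.
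\end{proof}

\section{Stability of the ball at scale $L$}\label{sec:stab}

\begin{proposition}\label{prop:order}
There is $C_1\ge1$ such that eventually $\delta_t^\pm\le C_1L$ and
\begin{equation}\label{eq:U}
\big|U_t(y)-d(r-|y|)_+^2\big|\le CL\big(L+(r-|y|)_+\big)\qquad\text{for }|y|\ge r-L^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\varphi(x)=|x|^2-r^2+t(g(x)-\mathsf g(r))$. By \eqref{eq:g} and Taylor's formula,
\begin{equation}\label{eq:phi}
\varphi(x)=d(|x|-r)^2+O\big(1+\big||x|-r\big|^3/r\big)\qquad\text{for }\big||x|-r\big|\le4r^\vartheta .
\end{equation}
In particular $\varphi\ge-C$ there. Since $\Delta\varphi=1-t\one_{\{0\}}$, Lemma~\ref{lem:id} gives
\begin{equation}\label{eq:diff}
\Delta(V_R-\varphi)=-\one_{\Z^d\setminus A_t}\quad\text{on }B[R].
\end{equation}

\emph{Inner bound.} Take $R=\lceil r\rceil$. The function $V_R-\varphi$ is superharmonic on $B[R]$ and at least $-C$ on $\partial B[R]$. Hence
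\begin{equation}\label{eq:inner}
U_t\ge\varphi+N_{\lceil r\rceil}-C\quad\text{on }B[r].
\end{equation}
If $\delta_t^-\ge L$, apply this at a vacant site closest to the origin. Lemma~\ref{lem:noise} gives $(\delta_t^-)^2\le CL\delta_t^-$, so $\delta_t^-\le CL$.

\emph{Outer bound.} Let $\delta=\max(\delta_t^+,KL)$ with $K$ large, $R=\lceil r+2\delta\rceil$ and $V=V_R$. By Lemma~\ref{lem:noise} and the inner bound, $|N_R|\le CL\delta$ outside $A_t\cap B[r]$. So $V-\varphi\le CL\delta$ on $B[R]\setminus A_t$. Since $V-\varphi$ is harmonic on $A_t$,
\begin{equation}\label{eq:outer}
V\le\varphi+CL\delta\quad\text{on }B[R].
\end{equation}
Thus $V\le CL\delta$ on $\partial B[r]$. As $V$ is subharmonic on $B[R]\setminus\{0\}$ and zero off $B[R]$, the same bound holds everywhere outside $B[r]$. Also $V\ge-N_R\ge-CL\delta$ there.

For a ball $Q=B[z,2a]\subseteq B[R]\setminus\{0\}$, the mean of $V$ at the exit point of $Q$, minus $V(z)$, equals $\sum_{x\in A_t}G_Q(z,x)$. Therefore
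\begin{equation}\label{eq:mass}
|A_t\cap B[z,a]|\le Ca^{d-2}\max_{Q\cup\partial Q}|V| .
\end{equation}
If $\delta=\delta_t^+$, take for $z$ a farthest site of $A_t$ and $a=\delta/4$. Corollary~\ref{cor:dense} gives $\delta^d\le CL\delta^{d-1}$. So $\delta\le CL$ in every case. Now \eqref{eq:U} follows from \eqref{eq:inner}, \eqref{eq:outer}, the bound on $V$ outside $B[r]$, and Lemma~\ref{lem:noise}.
\end{proof}

Exit times increase with the domain, so the proposition also gives
\begin{equation}\label{eq:T}
T_t(x)=(r^2-|x|^2)_++O(rL),\qquad\text{and hence}\qquad\max_y\nu_t(y)=O(Lr^{1-d}).
\end{equation}

To prove Theorem~\ref{thm:main} it suffices to check four statements for each sign:
\begin{itemize}
\item[(U1)] $\PP(\delta_t^\pm\ge\alpha L)\to0$ for $\alpha>\alpha_d^\pm\sqrt{d-1}$;
\item[(U2)] $\limsup\delta_t^\pm/L\le\alpha_d^\pm\sqrt d$ almost surely;
\item[(L1)] $\liminf\delta_t^\pm/L\ge\alpha_d^\pm\sqrt{d-1}$ almost surely;
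\item[(L2)] $\limsup\delta_t^\pm/L\ge\alpha_d^\pm\sqrt d$ almost surely.
\end{itemize}
Indeed, (U1) and (L1) give the convergence in probability, and an almost surely convergent subsequence then gives equality in (L1).

\section{Proof of Theorem~\ref{thm:main} for $d\ge3$}\label{sec:high}

Throughout this section $L^2=\log r$.

\subsection{Clock construction and a finer odometer bound}

We build the process from thresholds, as in Sellke's construction of epidemics \cite{Sel}. Let $(E_y)_{y\ne0}$ be independent exponential variables of mean $1$. At step $s$, the \emph{residual clock} of a vacant site $y$ is $E_y-\sum_{s'<s}e_{s'}\nu_{s'}(y)$. Let $e_s$ be the smallest ratio of the residual clock to $\nu_s(y)$ over $y\in\partial A_s$, and let $Y_s$ be the minimiser.

By lack of memory, the residual clocks are independent mean $1$ exponentials given the past. It follows that $(A_s)$ is uIDLA, and that the $e_s$ are independent mean $1$ exponentials, independent of $(A_s)$. Moreover $E_y=\sum_se_s\nu_s(y)$. Put $\Lambda(y)=\sum_s\nu_s(y)$.

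\begin{lemma}\label{lem:clock}
(a) Eventually, $E_y\le CL\,T_t(y)/r$ for all $y\in A_t$ with $|y|\ge r-L$.

(b) Almost surely, $E_y\le(1+o(1))\Lambda(y)+o(\log|y|)$ as $|y|\to\infty$.
\end{lemma}

\begin{proof}
(a) By Proposition~\ref{prop:order}, $\nu_s(y)=0$ unless $t-CLr^{d-1}\le s<t$. Eventually the $e_s$ in this window sum to at most twice its length. Also $s\nu_s(y)\le\frac1{2d}\sum_{x\sim y}T_t(x)\le T_t(y)$.

(b) Fix $\ep\in(0,1)$ and $\theta=(d+1)/\ep$, and condition on $(A_s)$. By \eqref{eq:T}, $\max_s\nu_s(y)\to0$ as $|y|\to\infty$. So for large $|y|$ the conditional mean of $e^{\theta E_y}$ is $\prod_s(1-\theta\nu_s(y))^{-1}\le e^{(1+\ep)\theta\Lambda(y)}$. Thus $E_y\ge(1+\ep)\Lambda(y)+\ep\log|y|$ has conditional probability at most $|y|^{-d-1}$, which is summable.
\end{proof}

Let $R=\lceil r+3C_1L\rceil$, write $G,N,V$ for $G_R,N_R,V_R$, and let $\cL=B[R]\setminus B[r-2C_1L]$. Lemma~\ref{lem:green} and the bound $G(x,y)\le g(x-y)$ give the first of the estimates
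\begin{equation}\label{eq:layer}
\|G(\cdot,y)\|_2^2\le CL,\qquad\sum_{x\in\cL}G(x,y)\le CL^2\qquad(y\in\cL).
\end{equation}
The second holds because a walk in $\cL$ leaves $B[R]$ within $L^2$ steps with probability at least $c$. Let $\Phi=CL^{23/12}$ with $C$ large. Eventually $\eta_t'$ does not charge $\cL$. So Lemma~\ref{lem:noise} and the one-sided bound of Lemma~\ref{lem:conc} show that eventually
\begin{equation}\label{eq:oneside}
N(y)\le\Phi\quad\text{and}\quad N(y)-G(y,y)\eta_t(y)\le\Phi\qquad(y\in\cL).
\end{equation}
For the second inequality the test function is $G(\cdot,y)$ with its value at $y$ replaced by $0$.

\begin{lemma}\label{lem:fine}
For $y\in\cL$ we have $-o(L^2)\le V(y)\le d(r-|y|)_+^2+o(L^2)$.
\end{lemma}

\begin{proof}
The lower bound is $V\ge-N\ge-\Phi$. For the upper bound we show that the sites where $N$ is very negative are too rare to matter.

For $x\in\cL$ let $f_x=\sum_{y\in\cL}G(x,y)G(\cdot,y)$. By \eqref{eq:layer}, $\|f_x\|_2\le CL^{5/2}$. By Cauchy--Schwarz $f_x\le CL$ on $\cL$, hence everywhere by the maximum principle. So $|\eta_t''(f_x)|\le CL^{7/2}$ by Lemma~\ref{lem:conc}, while $|\eta_t'(f_x)|\le CL^2\Phi$ by Lemma~\ref{lem:noise}. Therefore
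\[
\sum_{y\in\cL}G(x,y)(\Phi-N(y))\le CL^2\Phi ,
\]
and all the terms are nonnegative. Let $\Phi'=L\sqrt\Phi=o(L^2)$, and let $W\subseteq\cL$ be the set of vacant sites of $B[R]$ at which $N<-\Phi'$. The function $\psi=\sum_{y\in W}G(\cdot,y)$ is then at most $CL^2\Phi/\Phi'=C\Phi'$ on $\cL$, and so everywhere.

By \eqref{eq:diff}, $V-\varphi-\psi$ is harmonic on $A_t\cup W$. At the other sites of $B[R]\cup\partial B[R]$ it is at most $\Phi'+C$. Hence $V\le\varphi+C\Phi'$ on $B[R]$. As after \eqref{eq:outer}, this implies $V\le C\Phi'$ outside $B[r]$.
\end{proof}

By \eqref{eq:mass} and Lemma~\ref{lem:fine}, for every fixed $\ep\in(0,1)$,
\begin{equation}\label{eq:sparse}
|A_t\cap B[z,\ep L/4]|=o(L^d)\qquad\text{for }|z|\ge r+\ep L .
\end{equation}
Summing over a covering and letting $\ep\to0$ gives $|A_t\setminus B[r]|=o(Lr^{d-1})$. Since $|B[r]|=t+O(r^{d-1})$,
\begin{equation}\label{eq:volume}
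|B[r]\setminus A_t|=o(Lr^{d-1}).
\end{equation}

\subsection{Inner error}

\begin{proof}[Proof of (U1) and (U2)]
Fix $\alpha>0$ and a small $\ep$, and split $\eta_t$ at $(1-\ep)t$. Suppose $\delta_t^-\ge\alpha L$. Eventually this gives a vacant $y$ with $\alpha L\le r-|y|\le C_1L$. By \eqref{eq:inner} and Lemma~\ref{lem:noise}, the function $f=G_{\lceil r\rceil}(\cdot,y)$ then satisfies $\eta_t''(f)\le-(1-\ep)d\alpha^2L^2$.

We have $0\le f\le g_0$ and $\|f\|_2^2\le CL$. Apply \eqref{eq:laplace} to $X=(1-\ep)\eta_t''(f)$ with $\lambda=-(1-\ep)/g_0$, and sum over $y$. The inequality above holds for some $y$ with probability at most
\[
r^{\,d-1-(1-\ep)^3d\alpha^2/g_0+o(1)} .
\]
For small $\ep$ this tends to $0$ if $\alpha^2>(d-1)g_0/d$, and it is summable along $t=b_n$ if $\alpha^2>g_0$. With \eqref{eq:interp} this proves both claims.
\end{proof}

\begin{proof}[Proof of (L1) and (L2)]
Let $y=Y_t$. Then $U_t(y)=0$ and $\eta_t(y)\le-\sum_{s<t}\nu_s(y)\le1-\Lambda(y)$. Eventually $y\in\cL$ and $B[y,L]\subseteq B[R]$, so $G(y,y)=g_0-o(1)$. By \eqref{eq:oneside},
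\[
G(y,y)(\Lambda(y)-1)\le\Phi-N(y)=\Phi+V(y).
\]
Lemmas~\ref{lem:fine} and~\ref{lem:clock}(b) now show that a site with a large clock is filled late:
\begin{equation}\label{eq:late}
g_0E_{Y_t}\le d\,(r_t-|Y_t|)_+^2+o(L^2).
\end{equation}

The shell $B[n]\setminus B[n-1]$ has at least $cn^{d-1}$ sites. So, except with probability $e^{-cn^\ep}$, one of them has $E_y\ge(d-1-\ep)\log n$. Let $0<\alpha<\sqrt{(d-1)g_0/d}$. By \eqref{eq:late}, almost surely each large shell contains a site that stays vacant as long as $r_t\le n+\alpha\sqrt{\log n}$. This is (L1). Since $\sum_y|y|^{-d}=\infty$, infinitely many sites have $E_y\ge d\log|y|$, and \eqref{eq:late} gives (L2).
\end{proof}

\subsection{Outer error}

\begin{proof}[Proof of (L1), (L2) and $\kappa_d>0$]
Fix a sequence of links, with $x_*=\sum_j(y_j-x_j)\ne0$ and $\mathsf c=\sum_{i\le j}\gamma_i|S_j|$. Fix $\alpha>0$ and $\ep\in(0,1)$, and put $\beta=\alpha^2\mathsf c/|x_*|^2$. Call $z$ a \emph{seed} if
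\[
r-\ep L\le|z|\le r,\qquad z\cdot x_*\ge(1-\ep)|z||x_*|,\qquad T_t(z)\ge r/L^2 .
\]
At least $cLr^{d-1}$ sites satisfy the first two conditions. By \eqref{eq:volume}, all but $o(Lr^{d-1})$ of them are occupied. An occupied one that fails the third condition has $E_z\le C/L$, by Lemma~\ref{lem:clock}(a), and a Chernoff bound shows that there are $O(r^{d-1})$ such sites. So eventually there are at least $r^{d-1}L^{-2d}$ seeds at mutual distances greater than $L^2$. Condition on $\cF_t$ and suppose that such a family exists.

Let $K=\lfloor\alpha L/|x_*|\rfloor$. Take $K$ translates of the first link, then $K$ of the second, and so on. Place the initial point $x$ of the first copy at $0$, and that of each later copy at the final point $y$ of the previous one. This chain ends at $Kx_*$. List its sites as $w_1=0,w_2,\dots,w_k$, copy after copy and with repetitions, so that $k=O(L)$. Within a copy, begin with the initial point and make every other site adjacent to an earlier site of that copy. If $w_i$ is listed in a copy of link $j$, put
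\[
q_i=L^{-5}e^{-K(\gamma_1+\dots+\gamma_j)} .
\]

Let $z$ be a seed and $t\le s\le2t$. Suppose that $z+w_1,\dots,z+w_{i-1}$ belong to $A_s$ and $z+w_i$ does not. Apply the inequality $T_s(y)\ge\PP_y(\text{hit $x$ before leaving $A_s$})\,T_s(x)$ to each completed copy, and then along a path of bounded length in the current copy. This gives
\[
\nu_s(z+w_i)\ge c\,L^3q_i\,r^{1-d}.
\]
Let $\ell=\lfloor r^{d-1}/L^2\rfloor$ and cut $[t,t+k\ell)$ into $k$ blocks of length $\ell$. Except with probability $e^{-r}$, the $e_s$ in each block sum to at least $\ell/2$. On that event, a site that has the rate above throughout a block loses more than $q_i$ from its clock.

Call $z$ \emph{lucky} if every vacant $z+w_i$ has residual clock at most $q_i$ at time $t$. By induction on $i$, on the same event a lucky seed has $z+w_i\in A_{t+i\ell}$ for all $i$. The seeds of our family are lucky independently, each with probability at least
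\[
\prod_i(q_i/2)=\exp\big(-K^2\mathsf c-O(L\log L)\big)=r^{-\beta+o(1)} .
\]
Since $|z+Kx_*|\ge|z|+(1-\ep)K|x_*|$ and $k\ell=o(r^{d-1})$, we find that eventually
\[
\PP\big(\delta^+_{t+k\ell}\ge((1-\ep)\alpha-2\ep)L\ \big|\ \cF_t\big)\ge1-\exp\big(-r^{d-1-\beta+o(1)}\big)-e^{-r}.
\]
If $\beta<d-1$, Borel--Cantelli and \eqref{eq:interp} give $\liminf\delta_t^+/L\ge(1-\ep)\alpha-2\ep$. If $\beta<d$, the right side exceeds $1/r$. The time windows for $t=b_n$ are disjoint, so the conditional Borel--Cantelli lemma gives the same lower bound for the $\limsup$. Now let $\ep\to0$ and optimise over the links. Proposition~\ref{prop:order} forces $\kappa_d>0$, and (L1) and (L2) follow.
\end{proof}

For the upper bounds we need to know that no thin set is cheaper than a chain of links.

\begin{lemma}\label{lem:cost}
Fix $\alpha,C>0$ and let $m=\alpha L$. Let $S\subseteq B[z,m]$ be connected, with $z\in S$, $|S|\le CL^{3/2}$ and $\Gamma:=S\setminus B[z,m-1]\ne\emptyset$. Let $h(y)=\PP_y(\text{hit $\Gamma$ before leaving $S$})$. Then, uniformly in $S$,
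\[
\prod_{y\in S}h(y)\le r^{-\kappa_d\alpha^2+o(1)}.
\]
\end{lemma}

\begin{proof}
Put $\tau=-\log h$ on $S$. It changes by at most $c_0=\log(2d)$ along an edge of $S$. Let $w=L^{1/4}$, let $\theta$ be uniform in $(0,1)$, and set
\[
l_j=(j-\theta)w,\qquad S_j=\{y\in S:\ l_{j-1}-c_0\le\tau(y)\le l_j+1\}.
\]
Choose $J\ge1$ with $\tau(z)\in(l_{J-1},l_J]$, and set $z_J=z$.

Suppose $j\ge1$ and $\tau(z_j)\in(l_{j-1},l_j]$. Run a walk from $z_j$ until it leaves $S$, or hits $\{\tau>l_j+1\}$, or hits $\Gamma\cup\{\tau\le l_{j-1}\}$. Let $p$ be the probability of the last case, in which the walk has stayed in $S_j$. Optional stopping for $h$ gives $e^{-l_j}\le e^{-l_j-1}+pe^{c_0-l_{j-1}}$, so $p\ge ce^{-w}$. Hence some endpoint $z_{j-1}$ is hit before leaving $S_j$ with probability at least $ce^{-w}/|S|$. If $j\ge2$ then $\tau(z_{j-1})\in(l_{j-2},l_{j-1}]$, and we continue. At the end $z_0\in\Gamma$.

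The component of $z_j$ in $S_j$, with initial point $z_{j-1}$ and final point $z_j$, is a link of weight at most $w+O(\log L)$. The total displacement of these links has norm at least $m-1$. Also $jw\le\tau+3w$ on $S_j$. So \eqref{eq:kappa} gives
\[
\kappa_d(m-1)^2\le(1+o(1))\sum_{j\ge1}jw|S_j|\le(1+o(1))\sum_{y\in S}(\tau(y)+3w)\,\#\{j\ge1:y\in S_j\}.
\]
Average over $\theta$. The last cardinality has mean at most $1+(c_0+1)/w$, and $w|S|=o(L^2)$. Thus $\sum_S\tau\ge\kappa_d\alpha^2L^2-o(L^2)$.
\end{proof}

\begin{proof}[Proof of (U1) and (U2)]
Fix $\alpha>0$ and $\ep\in(0,1)$, and suppose $z\in A_t$ has $|z|\ge r+(\alpha+\ep)L$. Let $m=\alpha L$ and let $S$ be the component of $z$ in $A_t\cap B[z,m]$.

For $z'\in B[z,m]$, start from \eqref{eq:sparse} and apply Lemma~\ref{lem:halve} repeatedly until $M$ is of order $L^{3/2}$. The widths sum to $o(L)$, so $|A_t\cap B[z',\ep L/8]|\le CL^{3/2}$. A bounded number of these balls cover $B[z,m]$, so $|S|\le CL^{3/2}$. As $A_t$ is connected, $S$ satisfies the hypotheses of Lemma~\ref{lem:cost}.

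A walk that leaves $S$ before hitting $\Gamma$ leaves $A_t$ at the same step. By \eqref{eq:T}, $T_t(y)\le(m+1)^2+CrLh(y)$ on $S$. Since $h\ge(2d)^{-|S|}\ge r^{-1/2}$, the second term dominates. Lemma~\ref{lem:clock}(a) then gives
\[
E_y\le L^3h(y)\quad\text{for all }y\in S .
\]
For a deterministic pair $(z,S)$ this event has probability at most $L^{3|S|}\prod_Sh\le r^{-\kappa_d\alpha^2+o(1)}$. There are $O(Lr^{d-1})$ choices of $z$ with $r\le|z|\le r+C_1L$, and for each there are $e^{O(L^{3/2})}=r^{o(1)}$ connected sets $S$. So eventually $\delta_t^+\ge(\alpha+\ep)L$ implies an event of probability at most $r^{d-1-\kappa_d\alpha^2+o(1)}$. We conclude as for the inner error.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for $d=2$}\label{sec:plane}

\subsection{Flatness of the boundary}

We first show that the boundary is flat at scale $L$. The method is a blow-up, as in the regularity theory of the obstacle problem \cite{Caf}.

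\begin{lemma}\label{lem:flat}
Almost surely, every sequence of pairs $(t,z)$ with $t\to\infty$, $z\in\Z^2$ and $\big||z|-r\big|\le2$ has a subsequence along which the following holds for some $h\in\R$. For all $K,\ep>0$ and all late enough terms, a site $x\in B[z,KL]$ belongs to $A_t$ if $|x|\le r+(h-\ep)L$, and does not if $|x|\ge r+(h+\ep)L$.
\end{lemma}

\begin{proof}
Let $Q=B[z,L^{5/4}]$. The functions $f=G_Q(\cdot,x)$ satisfy $\|f\|_\infty\le C\log L$ and $\|f\|_1\le CL^{5/2}$. Eventually $\eta_t'$ does not charge $Q$. So Lemma~\ref{lem:conc} gives $N_Q=O(L^{7/4}\sqrt{\log L})=o(L^2)$, uniformly in $z$.

By \eqref{eq:U}, Lemma~\ref{lem:id} and \eqref{eq:grad}, the functions $y\mapsto L^{-2}V_Q(z+Ly)$ are locally bounded and locally Lipschitz, uniformly along the sequence. Pass to a subsequence along which they converge locally uniformly to a function $w$ on $\R^2$, the rescaled indicators of $A_t$ converge weakly to some $\chi:\R^2\to[0,1]$, and $z/|z|\to e$. Then $w$ is also the limit of the rescaled $U_t$. Put $p=-y\cdot e$, and write $\nabla^2$ for the continuum Laplacian. We have
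\[
w\ge0,\qquad\nabla^2w=4\chi,\qquad|w-2p_+^2|\le C(1+p_+).
\]
Moreover $w=0$ on $\{p<-C_1\}$, and $\chi=1$ on $\{w>0\}\cup\{p>C_1\}$.

The function $w-2p^2$ is harmonic on $\{p>C_1\}$ and is $O(p)$ there, so its gradient is bounded on $\{p>2C_1\}$. Hence, for $e'\perp e$, the function $(w-w(\cdot+e'))_+$ is bounded on $\R^2$. It is subharmonic, because $\nabla^2w=4$ wherever this function is positive. A bounded subharmonic function on the plane is constant, so this one is zero. Thus $w$ depends only on $p$. It is convex and $C^1$, and $w''=4$ where $w>0$. So $w=2(p+h)_+^2$ for some $h$.

On compact subsets of $\{p>-h\}$ the rescaled $U_t$ is positive for late terms, so the corresponding sites are occupied. On $\{p<-h\}$ we have $\chi=0$, so a compact subset corresponds to $o(L^2)$ occupied sites. Corollary~\ref{cor:dense} with $a=\ep L/2$ then excludes any occupied $x\in B[z,KL]$ with $|x|\ge r+(h+\ep)L$.
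\end{proof}

From now on $n$ is a large real number, $L=\log n$ and $\rho=10C_1L$. Identify $\R^2$ with $\mathbb C$. For $n\le|u|\le2n$ define
\[
t(u)=\lfloor\pi|u|^2\rfloor,\quad\zeta_u=(|u|+\rho)\frac u{|u|},\quad f_u(x)=\frac1{\pi|u|}\re\frac x{\zeta_u-x},\quad H(u)=\sum_{x\in A_{t(u)}}f_u(x).
\]
For $|x|<|\zeta_u|$, the function $f_u$ is harmonic in the continuum sense, and its derivatives of order $k\ge0$ are $O(|\zeta_u-x|^{-1-k})$. The number $H(u)$ is a smoothed height of the boundary near $u$.

\begin{lemma}\label{lem:H}
Let $a\in[n,2n]$ and let $I$ be a finite $1$-dense subset of the circle $\{|u|=a\}$. Then $\delta^\pm_{t(a)}=\max_{u\in I}(\pm H(u))+o(L)$, uniformly in $a$ and $I$.
\end{lemma}

\begin{proof}
Write $t=t(a)$. Let $A^\square$ be the union of the unit squares centred in $A_t$, and let $\mathbb D$ be the disc of radius $r_t$, which has the same area. The Poisson kernel
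\[
P_u(x)=1+2\pi af_u(x)=\frac{|\zeta_u|^2-|x|^2}{|\zeta_u-x|^2}
\]
is positive and has mean $1$ on each centred circle of radius less than $|\zeta_u|$. By the midpoint rule,
\[
H(u)=\frac1{2\pi a}\int(\one_{A^\square}-\one_{\mathbb D})P_u+O(1/\rho).
\]
Hence $\pm H(u)\le\delta_t^\pm+C$.

The integrand vanishes unless $\big||x|-a\big|\le3C_1L$. On each such circle, the points at distance more than $KL$ from $u$ carry a fraction $O(1/K)$ of the mass of $P_u$. Thus $H(u)=hL+o(L)$ along any subsequence given by Lemma~\ref{lem:flat}, with $z$ a site nearest to $u$.

Now choose $u\in I$ closest in direction to a site realising $\delta_t^\pm$. Along such a subsequence, Lemma~\ref{lem:flat} gives $\delta_t^\pm\le\pm hL+o(L)=\pm H(u)+o(L)$. Every sequence has such a subsequence, so this bound holds uniformly.
\end{proof}

\subsection{Comparison with a Gaussian field}

Fix $\ep\in(0,1/2)$ and let $t_0=\lceil\ep^2n^2\rceil$. Call $s$ \emph{good} if $\delta_s^\pm\le2C_1L$. Almost surely, for large $n$ every $s\in[t_0,4\pi n^2]$ is good. Let $Y_s^\circ$ be independent uniform points on the circles $\{|x|=r_s\}$, independent of the process, and include $Y_s^\circ$ in $\cF_{s+1}$. For $t_0\le s<t(u)$ put
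\[
\xi_s^\circ(u)=\frac{t(u)}{s+1}f_u(Y_s^\circ),\qquad
\xi_s(u)=\begin{cases}\frac{t(u)}{s+1}\big(f_u(Y_s)-\nu_s(f_u)\big)&\text{if $s$ is good,}\\ \xi_s^\circ(u)&\text{otherwise,}\end{cases}
\]
\[
\rho_s(u)=|\zeta_u|-r_s\in[\rho,3n],\qquad\sigma_s(u)=\frac L{n\rho_s(u)^2}+\frac1{n^2}\log\frac{9n}{\rho_s(u)} .
\]
For other $s$, set $\xi_s(u)=\xi_s^\circ(u)=\sigma_s(u)=0$. Each unit interval contains $O(n)$ of the numbers $\rho_s(u)$, so
\begin{equation}\label{eq:sigma}
\sum_s\sigma_s(u)\le C .
\end{equation}
The $\xi_s$ are martingale differences. Let $Z_s$ be centred Gaussian fields with the covariance of $\xi_s^\circ$, independent of each other and of everything else. Put $M=\sum_s\xi_s$ and $Z=\sum_sZ_s$.

For good $s\in[t_0,t(u))$ and $x\in A_s$ we have $T_s(x)\le Cn|\zeta_u-x|$. Taylor's formula to fourth order gives $|\Delta f_u(x)|\le C|\zeta_u-x|^{-5}$. Hence
\begin{equation}\label{eq:drift}
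\sum_xT_s(x)|\Delta f_u(x)|\le Cn/\rho_s(u)^2 .
\end{equation}

\begin{lemma}\label{lem:HM}
Almost surely, $\sup_u|H(u)-M(u)|\le C_2\ep L$ for large $n$, where $C_2$ does not depend on $\ep$.
\end{lemma}

\begin{proof}
Test \eqref{eq:step} against $f_u$, and sum over $t_0\le s<t(u)$. By \eqref{eq:drift},
\[
H(u)-M(u)=\frac{t(u)}{t_0}\sum_{x\in A_{t_0}}f_u(x)+o(1).
\]
Write $f_u(x)=\frac1{\pi|u|}\re(x/\zeta_u)+\tilde f(x)$. The function $\tilde f$ has integral zero on the disc of radius $r_{t_0}$. For $|x|\le\ep n$ it satisfies $|\tilde f|\le C\ep^2/n$ and $|\nabla\tilde f|\le C\ep/n^2$, with absolute constants. The unit squares centred in $A_{t_0}$ differ from that disc by an area at most $C\ep nL$. So $\tilde f$ contributes at most $C\ep^{-2}\cdot\ep^3L$.

The linear part contributes at most $|\bar x_{t_0}|$, where $\bar x_s$ is the centre of mass of $A_s$. The increments $\bar x_{s+1}-\bar x_s=(Y_s-\bar x_s)/(s+1)$ are martingale differences, bounded by $Cs^{-1/2}$ when $A_s\subseteq B[2r_s]$. Multiply them by the indicator of this event and divide by $\log(s+1)$. The resulting martingale is bounded in $L^2$, so it converges. Kronecker's lemma gives $\bar x_s=o(\log s)$.
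\end{proof}

\begin{lemma}\label{lem:cov}
For $t_0\le s<t(u)$ we have $|\xi_s(u)|\le C/\rho_s(u)$ and $\Var Z_s(u)\le C/(n\rho_s(u))$. For all $s,u,v$,
\begin{gather}
\big|\EE[\xi_s(u)\xi_s(v)\mid\cF_s]-\EE[Z_s(u)Z_s(v)]\big|\le C(\sigma_s(u)+\sigma_s(v)),\label{eq:two}\\
\EE[|\xi_s(u)|^3\mid\cF_s]+(\Var Z_s(u))^{3/2}\le C\sigma_s(u),\label{eq:three}\\
\EE[Z(u)Z(v)]=\frac1{2\pi}\log\frac n{\rho+|u-v|}+O(1).\label{eq:logcov}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $|\xi_s(u)|$ follows from the bound on $f_u$. Let $F=f_uf_v$, $\omega=\pi\zeta_u\bar\zeta_v$ and $t_1=\min(t(u),t(v))$. Expanding $f_u$ and $f_v$ in geometric series gives, for $s<t_1$,
\[
\EE F(Y_s^\circ)=\frac1{2\pi^2|u||v|}\re\frac s{\omega-s}.
\]
This gives the bound on $\Var Z_s(u)$, and also
\[
\EE[Z(u)Z(v)]=\frac{|u||v|}2\re\int_{t_0}^{t_1}\frac{ds}{s(\omega-s)}+O(1)
=\re\Big(\frac{|u||v|}{2\omega}\Big)\log\frac{n^2}{|\omega-t_1|}+O(1).
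\]
Here $|\omega-t_1|$ is of order $n(\rho+|u-v|)$, and $|u||v|/(2\omega)=1/(2\pi)+O((\rho+|u-v|)/n)$. This proves \eqref{eq:logcov}.

The left side of \eqref{eq:two} vanishes unless $s\in[t_0,t_1)$ is good. In that case put $T^\circ(x)=(r_s^2-|x|^2)_+$. Lemma~\ref{lem:id} and Green's formula give, respectively,
\[
s\,\nu_s(F)=\sum_{A_s}F+\sum T_s\,\Delta F,\qquad
s\,\EE F(Y_s^\circ)=\int_{|x|<r_s}F+\frac14\int T^\circ\,\nabla^2F .
\]
Let $\rho_*=\min(\rho_s(u),\rho_s(v))$ and $\ell(x)=\min(|x-\zeta_u|,|x-\zeta_v|)$. On the disc of radius $r_s+3C_1L$ we have $\ell\ge\rho_*/2$, and the derivatives of $F$ of order $k$ are $O(\ell^{-2-k})$. So both first terms are $O(\log(9n/\rho_*))$.

For the second terms, let $x'$ lie in the unit square centred at a site $x$. Then $T_s(x)=T^\circ(x')+O(nL)$ as in \eqref{eq:T}. Also $T^\circ(x')\le Cn\ell(x')$ and $\Delta F(x)=\frac14\nabla^2F(x')+O(\ell(x')^{-5})$. Integrating over the same disc, the second terms differ by at most $CnL\int\ell^{-4}\le CnL/\rho_*^2$. Dividing by $s$,
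\[
|\nu_s(F)-\EE F(Y_s^\circ)|\le C(\sigma_s(u)+\sigma_s(v)).
\]
Lemma~\ref{lem:id} and \eqref{eq:drift} also give $s|\nu_s(f_u)|\le\sum_{A_s}|f_u|+Cn\le Cn$. So $\nu_s(f_u)\nu_s(f_v)=O(n^{-2})$, and \eqref{eq:two} follows. Finally, \eqref{eq:three} follows from \eqref{eq:two} and the first two bounds.
\end{proof}

The next lemma is a Lindeberg replacement for a smoothed maximum, in the spirit of \cite{Cha,CCK,BO}. The sum $\sum_s\max_u\sigma_s(u)$ can be large, so the errors are absorbed into a separate drift for each $u$. The proof is in the appendix.

\begin{lemma}\label{lem:lind}
Fix $\lambda,\beta>0$ and an integer $m\ge1$. Let $I$ be the disjoint union of nonempty subsets $I_1,\dots,I_m$ of $\{n\le|u|\le2n\}$, with $|I|\le n^2$. For $x\in\R^I$ put
\[
\Psi(x)=\frac1{m\beta}\sum_{j=1}^m\log\sum_{u\in I_j}e^{\beta x_u}.
\]
Then $\EE e^{-\lambda\Psi(\pm M)}\le C\,\EE e^{-\lambda\Psi(Z)}$ for large $n$.
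\end{lemma}

\subsection{Inner and outer errors}

\begin{proof}[Proof of (U1) and (U2)]
For fixed $\lambda\in\R$, Lemma~\ref{lem:cov} gives
\[
\EE[e^{\lambda\xi_s(u)}\mid\cF_s]\le\exp\big(\tfrac12\lambda^2\Var Z_s(u)+C\sigma_s(u)\big).
\]
By \eqref{eq:sigma} and \eqref{eq:logcov}, $\EE e^{\lambda M(u)}\le Cn^{\lambda^2/(4\pi)}$. Taking $\lambda=\pm2\pi\alpha$ yields $\PP(|M(u)|\ge\alpha L)\le Cn^{-\pi\alpha^2}$.

For (U1), take $n=r_t$ and sum over a $1$-dense set of $O(n)$ points of the circle of radius $n$. The sum tends to $0$ if $\pi\alpha^2>1$. For (U2), take $n=2^j$ and sum over such sets on all circles of integer radius in $[n,2n]$. The result is summable in $j$ if $\pi\alpha^2>2$. Lemmas~\ref{lem:H} and~\ref{lem:HM} and \eqref{eq:interp} finish the proof, since $\ep$ is arbitrary.
\end{proof}

For the lower bounds we use a special case of a theorem of Ding, Roy and Zeitouni \cite[Theorem 1.2]{DRZ}. \emph{If centred Gaussian fields on $\{1,\dots,N\}^k$ have covariance $\log N-\log(1+|i-i'|)+O(1)$, uniformly in $i$, $i'$ and $N$, then their expected maximum is $(\sqrt{2k}+o(1))\log N$.}

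\begin{proof}[Proof of (L1) and (L2)]
Let $k\in\{1,2\}$, $\lambda=\lceil4/\ep\rceil$, $m=\lambda^2$, $\beta=2/\ep$ and $N=\lfloor n/(m\rho)\rfloor$. For $1\le j\le m$, let $I_j$ consist of the points with argument $2\pi j/m+i_1\rho/n$ and modulus $n+i_2\rho$. Here $1\le i_1\le N$, while $i_2=0$ if $k=1$ and $1\le i_2\le N$ if $k=2$. Let $\Psi_0(x)=\frac1m\sum_j\max_{I_j}x$. Then
\[
\Psi_0(x)\le\Psi(x)\le\max_Ix+\ep L .
\]

By \eqref{eq:logcov}, the cited theorem applies to $\sqrt{2\pi}Z$ on each $I_j$. So $\EE\Psi_0(Z)=(\sqrt{k/\pi}+o(1))L$. Next, $\Psi_0(Z)$ is the maximum of the Gaussian variables $\frac1m\sum_jZ(u_j)$ with $u_j\in I_j$. Distinct blocks are at distance at least $cn$, so these variables have variance at most $L/(2\pi m)+O(1)$. Gaussian concentration gives
\[
\EE e^{-\lambda\Psi_0(Z)}\le\exp\Big(-\lambda\sqrt{k/\pi}\,L+\frac{L}{4\pi}+o(L)\Big).
\]
By Lemma~\ref{lem:lind} and Markov's inequality, for large $n$,
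\[
\PP\Big(\max_I(\pm M)\le(\sqrt{k/\pi}-3\ep)L\Big)\le\exp\Big(-2\lambda\ep L+\frac L{4\pi}+o(L)\Big)\le n^{-7}.
\]
This is summable over $n=r_t$, $t\ge1$. By Lemmas~\ref{lem:H} and~\ref{lem:HM}, eventually some $u\in I$ has
\[
\delta^\pm_{t(u)}\ge\big(\sqrt{k/\pi}-(C_2+4)\ep\big)L .
\]
If $k=1$ then $t(u)=t$, and letting $\ep\to0$ gives (L1). If $k=2$ then $t\le t(u)\le4t$, and we get (L2). This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section*{Appendix: Proofs of Lemmas~\ref{lem:green} and~\ref{lem:lind}}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
We use an image charge, as in \cite{JLS2}. Increasing $R$ by a constant, we may assume that $k$ is large. Let $y^*=y+4ky/|y|$. Let $p$ be a probability measure with mean $y^*$ on the corners of a lattice cube containing $y^*$, and put
\[
\phi(x)=g(x-y)-\sum_wp(w)g(x-w).
\]
Then $\Delta\phi=-\one_{\{y\}}$ on $B[R]$. For $x\in B[R+1]$ we have $|x-y^*|^2\ge|x-y|^2+8k^2$. If also $x\ne y$, then \eqref{eq:g} and Taylor's formula give
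\[
\phi(x)=\mathsf g(|x-y|)-\mathsf g(|x-y^*|)+O(|x-y|^{-d}).
\]
On $\partial B[R]$ we have $|x-y|\ge k-1$. There the main term is at least $ck^2|x-y|^{-d}$, so $\phi\ge0$. By the maximum principle $G_R(\cdot,y)\le\phi$ on $B[R]$. The main term is always at most $Ck|x-y|^{1-d}$, and $\phi(y)\le Ck$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lind}]
The two signs are treated alike. Let $F=e^{-\lambda\Psi}$ and $q_u=-\partial_uF>0$. For $u\in I_j$,
\[
\log q_u(x)=\log(\lambda/m)+\beta x_u-\log\sum_{v\in I_j}e^{\beta x_v}-\lambda\Psi(x).
\]
The absolute values of the first and second partial derivatives of the right side have bounded sums. Hence
\[
\sum_v|\partial_u\partial_vF|+\sum_{v,w}|\partial_u\partial_v\partial_wF|\le Cq_u,\qquad
e^{-C\|y\|_\infty}\le\frac{q_u(x+y)}{q_u(x)}\le e^{C\|y\|_\infty}.
\]
Since $3|y_uy_vy_w|\le|y_u|^3+|y_v|^3+|y_w|^3$, the second-order Taylor expansion of $F(x+y)$ at $x$ has remainder at most $Ce^{C\|y\|_\infty}\sum_uq_u(x)|y_u|^3$.

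The norm $\|\xi_s\|_\infty$ is bounded. Each fixed exponential moment of $\|Z_s\|_\infty$ is bounded too, because there are at most $n^2$ coordinates, each of variance $O(1/n)$. So \eqref{eq:two}, \eqref{eq:three} and Cauchy--Schwarz give, for every $x$,
\[
\EE[F(x+\xi_s)\mid\cF_s]\le\EE F(x+Z_s)+C\sum_uq_u(x)\sigma_s(u).
\]
On the other hand, if $K\|\sigma_s\|_\infty\le1$, then
\[
\EE F(x+Z_s-K\sigma_s)\ge\EE F(x+Z_s)+cK\sum_uq_u(x)\sigma_s(u),
\]
with $c$ independent of $K$. Take $K=C/c$, which is allowed for large $n$. Then
\[
\EE[F(x+\xi_s)\mid\cF_s]\le\EE F(x+Z_s-K\sigma_s).
\]
Replace the $\xi_s$ by $Z_s-K\sigma_s$ one at a time, beginning with the last. This gives $\EE F(M)\le\EE F(Z-K\sum_s\sigma_s)$. Finally, $\Psi$ is $1$-Lipschitz for the supremum norm, so by \eqref{eq:sigma} the right side is at most $C\,\EE F(Z)$.
\end{proof}

\end{document}
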